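# The automorphism group of a universal sofic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Păunescu proved that every automorphism of a metric ultraproduct of symmetric groups preserves conjugacy classes. We determine, in ZFC and for every ultrafilter, all isomorphisms between such groups. The automorphism group splits over the inner automorphisms, and the outer automorphism group is the automorphism group of an explicit ring of nonstandard integers. Consequently, the outer automorphism group is left-orderable, and an automorphism is inner exactly when it preserves the conjugacy classes of pairs.

## 1. Introduction

Let $\mathcal U$ be an ultrafilter on a set $I$, let ${}^*\mathbb Z=\mathbb Z^I/\mathcal U$, and let $n=(n_k)/\mathcal U$ be an infinite positive element, so that $\lim_{\mathcal U}n_k=\infty$. Write $\operatorname{Sym}(n)=\prod_{\mathcal U}\operatorname{Sym}(n_k)$ for the discrete ultraproduct. The *universal sofic group* $S(n)$ is its quotient by the permutations that move an infinitesimal proportion of the points [ES].

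### Previous results

- Păunescu [P] proved that automorphisms of $S(n)$ preserve the Hamming metric and all conjugacy classes. Hayes and Kunnawalkam Elayavalli [HK] showed that they act on the Loeb measure algebra.
- Under CH, and for $I=\mathbb N$, there are outer automorphisms [CL].
- Thomas [T], assuming that CH fails, and Alekseev and Thom [AT], in ZFC, produced many non-isomorphic universal sofic groups.
- De Bondt and Thom classified the isomorphisms of metric *reduced* products under OCA and Martin's axiom [DT1]. Recently they proved it consistent that some universal sofic groups have no outer automorphisms [DT2]. They use Shelah's ultrafilters [S] that are rigid for incidence structures. Under the weaker hypothesis of rigidity for finite fields, used by Lücke and Thomas [LT] for discrete ultraproducts, they obtain partial results.

These results do not determine $\operatorname{Aut}S(n)$ for a general ultrafilter. We do so here.

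### New results

For an infinite $a\in{}^*\mathbb N$, put
$$\mathbb Z\langle a\rangle=\{x\in{}^*\mathbb Z:\ |x|\le a^C\text{ for some }C\in\mathbb N\},\qquad R(n)=\mathbb Z\langle n^n\rangle=\mathbb Z\langle n!\rangle .$$
Write $a\sim b$ if $a/b-1$ is infinitesimal. In that case $R(a)=R(b)$, and adding fixed points identifies $S(a)$ with $S(b)$.

Let $n'$ be an infinite positive element of a possibly different ultrapower. We show in Section 3 that a ring isomorphism $\alpha:R(n)\to R(n')$ with $\alpha(n)\sim n'$ induces a group isomorphism
$$\Phi_\alpha:S(n)\to S(n'),\qquad \sigma\mapsto\alpha\sigma\alpha^{-1}.$$

**Theorem A.** *Every group isomorphism $S(n)\to S(n')$ equals $\operatorname{Ad}(g)\circ\Phi_\alpha$ for a unique $g\in S(n')$ and a unique ring isomorphism $\alpha:R(n)\to R(n')$ with $\alpha(n)\sim n'$. Every automorphism $\alpha$ of $R(n)$ satisfies $\alpha(n)\sim n$. Hence*
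$$\operatorname{Aut}S(n)\cong S(n)\rtimes\operatorname{Aut}R(n),\qquad \operatorname{Out}S(n)\cong\operatorname{Aut}R(n).$$

A *sofic representation* is a homomorphism into $S(n)$ under which every nontrivial element moves almost every point.

**Corollary B.**

1. *Every isomorphism $S(n)\to S(n')$ lifts to an isomorphism of discrete ultraproducts $\operatorname{Sym}(n)\to\operatorname{Sym}(n'')$, for some $n''\sim n'$.*
2. *An automorphism of $S(n)$ is inner if and only if it preserves the simultaneous conjugacy class of every pair. It suffices that it preserve the conjugacy class of every sofic representation of $\mathrm{SL}_2(\mathbb Z)$.*
3. *$\operatorname{Out}S(n)$ is left-orderable. In particular, every automorphism of finite order is inner.*
4. *If the fields ${}^*\mathbb Z/(p)$, for primes $p\le n$ of ${}^*\mathbb Z$, are pairwise non-isomorphic, then $\operatorname{Out}S(n)=1$.*

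By (2), Păunescu's theorem fails for pairs for every outer automorphism. By (4), rigidity for finite fields already gives the conclusion of [DT2, Theorem 1.1], for every sequence of degrees. The next theorem shows that (3) is optimal.

**Theorem C.** *In ZFC, every left-orderable group of cardinality at most $\mathfrak c=2^{\aleph_0}$ embeds in $\operatorname{Out}S(n)$ for some ultrafilter on $\mathbb N$ and some infinite $n$. Under CH, it embeds for every nonprincipal ultrafilter on $\mathbb N$ and every infinite $n$.*

In the ZFC assertion, $n_k\to\infty$ along the ultrafilter. We do not decide whether this can be arranged with an ordinary limit.

### Method

From De Bondt and Thom [DT2] we take the idea that an isomorphism carries a locally testable code to an internal set. We apply it to *computations*, using the quasilinear PCP theorem. This recovers arithmetic, together with all internal subsets, on an interval of length $n/(\log n)^c$. A sorting and error-correction argument then gains a factor $\log n$ at a time, and reaches $n\log n$ after finitely many steps.

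## 2. Preliminaries

We use the language of nonstandard analysis. An *internal* object is an ultraproduct of objects, and a *hyperfinite* set is an ultraproduct of finite sets. Theorems about finite objects apply to these by Łoś's theorem. Constants, including those in $O(\cdot)$, are standard. We put $[a]=\{0,\dots,a-1\}$.

For hyperfinite $X$, let $\mu$ be normalized counting measure, $P(X)$ the set of internal subsets, and $\operatorname{Sym}(X)$ the group of internal permutations. An internal set is *negligible* if its measure is infinitesimal. For sets and maps, $\approx$ means equality off a negligible set. For numbers, $\approx$ and $\lesssim$ allow an infinitesimal error. Put $\mathcal B(X)=P(X)/{\approx}$ and $S(X)=\operatorname{Sym}(X)/{\approx}$. We often denote a class by a representative.

An internal real function on a hyperfinite set attains its extrema. So if all its values are infinitesimal, its average is infinitesimal too.

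### Quoted results

**(Q1) Quasilinear assignment testers** (Dinur [D, §9, Corollary 9.3], building on [BS]; see also [GM]). There are constants $q,c_0\in\mathbb N$ and $\kappa>0$ with the following property. Suppose a Boolean circuit of size $s$, counting inputs, accepts the nonempty set $L$. Then there is a list of $O(s\log^{c_0}s)$ constraints, each on $q$ Boolean variables taken from the inputs and some auxiliary variables, such that:

- every $a\in L$ extends to an assignment satisfying all constraints;
- an assignment with input part $a$ violates at least a fraction $\kappa\operatorname{dist}(a,L)$ of the constraints, where $\operatorname{dist}$ is normalized Hamming distance.

Dinur uses binary constraints over a fixed alphabet. Writing the letters in binary gives this form.

**(Q2) Expanders** (see [D, §2], [L]). There are constants $d$ and $\eta>0$ such that every finite set $F$ has permutations $\tau_1,\dots,\tau_d$ with
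$$\sum_l|\tau_lD\,\triangle\, D|\ge\eta\min(|D|,|F\setminus D|)\qquad(D\subseteq F).$$

**(Q3) Selberg's theorem** (see [L, Ch. 4]). The same inequality holds, with a uniform constant, for two fixed generators of $\mathrm{SL}_2(\mathbb Z)$ in every transitive action factoring through some $\mathrm{SL}_2(\mathbb Z/N)$.

**(Q4) Bennett's theorem** (see [HP, Ch. V, §3]). The relation $x^y=z$ is definable in arithmetic by a formula with bounded quantifiers.

**(Q5) The Blum–Luby–Rubinfeld test** [BCHKS]. Every $h:\mathbb F_2^N\to\mathbb F_2$ is within distance $\Pr_{a,b}[h(a+b)\ne h(a)+h(b)]$ of a linear function.

### Four lemmas

**Lemma 2.1.** *If $u_1,u_2:X\to Y$ are internal and $u_1^{-1}a\approx u_2^{-1}a$ for all $a\in P(Y)$, then $u_1\approx u_2$.*

*Proof.* The average over $a$ of $\mu(u_1^{-1}a\triangle u_2^{-1}a)$ is $\frac12\mu\{u_1\ne u_2\}$. ∎

**Lemma 2.2.** *Suppose an internal map $h:P(Y)\to P(X)$ induces a unital Boolean homomorphism $P(Y)\to\mathcal B(X)$. Then there is an internal $p:X\to Y$ with $h(a)\approx p^{-1}a$ for all $a$.*

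*Proof.* Identify sets with vectors over $\mathbb F_2$. For each $x\in X$, apply (Q5) to $a\mapsto h(a)(x)$. We obtain an internal linear map $\ell(a)(x)=|a\cap J_x|\bmod2$, with $J_x\subseteq Y$, for which the average of $\mu(h(a)\triangle\ell(a))$ is infinitesimal. Given $a$, some $b$ therefore satisfies both $h(b)\approx\ell(b)$ and $h(a+b)\approx\ell(a+b)$. Hence $h(a)\approx\ell(a)$ for every $a$.

Since $\ell(Y)\approx X$, almost every $J_x$ is nonempty. If $|J_x|\ge2$, the bilinear form $\ell(a\cap b)(x)-\ell(a)(x)\ell(b)(x)$ is nonzero, so it is nonzero on at least a quarter of the pairs $(a,b)$. But $\ell(a\cap b)\approx\ell(a)\cap\ell(b)$ for all $a,b$. Thus almost every $J_x$ is a singleton $\{p(x)\}$. ∎

**Lemma 2.3.** *For infinite $M$ there is an internal $\gamma\subseteq[2M]$ such that the linear map $(Ga)_i=\sum_j\gamma_{i+j}a_j \bmod 2$ on $P([M])$ satisfies*
$$\mu(a)+\mu(Ga)\ge1/10\qquad(a\ne\varnothing).$$
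*The map $G$ has an internal circuit of size $O(M\log^2M)$.*

*Proof.* This is the usual Gilbert–Varshamov argument. For fixed $a\ne\varnothing$ and random $\gamma$, the vector $Ga$ is uniformly distributed. There are at most $2^{2MH(1/20)}<2^M$ pairs of vectors of total weight below $M/10$, where $H$ is binary entropy. A union bound gives $\gamma$. Fast polynomial multiplication [CK] gives the circuit. ∎

For automorphisms, the next lemma is contained in [P] and [HK]. We give a direct proof.

**Lemma 2.4.** *Let $X,X'$ be infinite hyperfinite sets. A group isomorphism $\Phi:S(X)\to S(X')$ induces a measure-preserving Boolean isomorphism $\Phi_*:\mathcal B(X)\to\mathcal B(X')$ with $\Phi_*(gA)=\Phi(g)\Phi_*(A)$.*

*Proof.* Let $|g|\in[0,1]$ be the measure of the support of $g$. Involutions in $S(X)$ lift to involutions, so their conjugacy classes are $\mathcal C_s=\{g:g^2=1,\ |g|=s\}$ for $0<s\le1$. Thus $\Phi(\mathcal C_s)=\mathcal C'_{h(s)}$ for a permutation $h$ of $(0,1]$.

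If $\mathcal C_u\subseteq\mathcal C_s^k$, then $u\le ks$. Conversely, the inclusion holds if $u=ks$, by using disjoint supports. It also holds if $k=2$ and $u\le2s$, as the following actions of the four-group $\langle a,b\rangle$ show.

- If $u\le s$, let the group act freely on measure $u$, and let $a=b$ move a further set of measure $s-u$.
- If $u\ge s$, let the group act freely on measure $2s-u$, and let each of $a,b$ alone move a further set of measure $u-s$.

In both cases $|a|=|b|=s$ and $|ab|=u$.

Therefore $u\le2s$ if and only if $h(u)\le2h(s)$. So $h$ is increasing and $h(1)=1$. Also $h(u/k)\ge h(u)/k$, and the same inequality for $h^{-1}$ gives equality. Hence $h$ fixes the rationals and is the identity.

Every element of $\mathcal B(X)$ is the support of some $a$ with $a^2=1$. Two such elements $a,b$ have disjoint supports exactly when $ab=ba$ and $|ab|=|a|+|b|$, and $\Phi$ preserves this condition. Disjointness determines inclusion. Hence $\Phi_*(\operatorname{supp}a)=\operatorname{supp}\Phi(a)$ is well defined and has the required properties. ∎

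## 3. Ring isomorphisms

A ring isomorphism $\alpha:\mathbb Z\langle a\rangle\to\mathbb Z\langle a'\rangle$ fixes $\mathbb Z$, and it preserves order by the four-square theorem. It therefore preserves standard parts of finite ratios and all relations defined with bounded quantifiers. By (Q4), it preserves exponentiation and digits. For a map $u$, write $u^\alpha=\alpha u\alpha^{-1}$.

**Lemma 3.1.**

(a) *Let $m$ be infinite. An isomorphism $([m],<,+,\times)\to([m'],<,+,\times)$, with $+$ and $\times$ regarded as ternary relations, extends to a ring isomorphism $\mathbb Z\langle m\rangle\to\mathbb Z\langle m'\rangle$ taking $m$ to $m'$.*

(b) *A ring isomorphism $\alpha:\mathbb Z\langle n\rangle\to\mathbb Z\langle n'\rangle$ with $\alpha(n)=n'$ extends to an isomorphism $R(n)\to R(n')$ if and only if $u\mapsto u^\alpha$ is a bijection between the internal self-maps of $[n]$ and those of $[n']$. The extension is unique.*

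*Proof.* (a) Let $b=\lfloor m^{1/4}\rfloor$, with image $b'$. Since $b^5\ge m$, also $b'^5\ge m'$. So the nonnegative elements of the two rings are the numbers with a standard number of digits in base $b$ and base $b'$, respectively. Apply the given isomorphism to each digit. The school algorithms for addition and multiplication take finitely many steps on numbers below $b^3$, so the resulting bijection preserves both operations. It extends the given map, because the expansion of any $x<m$ can be evaluated within $[m]$. Finally, $m-1$ maps to $m'-1$.

(b) An extension preserves base-$n$ digits, so it is unique. It takes $\sum_{i<n}u(i)n^i$ to a number with digit function $u^\alpha$, which is therefore internal. The same argument applies to the inverse.

Conversely, assume the condition on self-maps. By cutting domains into finitely many intervals and values into digits, it also holds for maps $[Cn]\to[n^2]$. Let $0\le x<n^{Cn}$ have digit function $\xi:[Cn]\to[n]$, and put
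$$\beta(x)=\sum_{i<Cn'}\xi^\alpha(i)\,n'^{\,i}.$$
This defines a bijection between the nonnegative parts of $R(n)$ and $R(n')$.

For $1\le e\le n^2$, the internal sequence $r(i)=\lfloor x/n^i\rfloor\bmod e$ satisfies
$$r(Cn)=0,\qquad r(i)=(n\,r(i+1)+\xi(i))\bmod e.$$
The sequence $r^\alpha$ is internal and satisfies the corresponding recursion. Internal induction gives
$$\beta(x)\bmod\alpha(e)=\alpha(x\bmod e).$$
Hence $\beta(x+y)-\beta(x)-\beta(y)$ and $\beta(xy)-\beta(x)\beta(y)$ are divisible by all positive integers up to $n'^2$. The least common multiple of these integers is at least $2^{n'^2-1}$, which exceeds every element of $R(n')$. Both differences therefore vanish. So $\beta$ extends to a ring isomorphism. It agrees with $\alpha$ on $[n]$, and hence on $\mathbb Z\langle n\rangle$. ∎

Now let $\alpha:R(n)\to R(n')$ be an isomorphism with $\alpha(n)\sim n'$. By (b), $\sigma\mapsto\sigma^\alpha$ is an isomorphism $\operatorname{Sym}(n)\to\operatorname{Sym}(\alpha(n))$. Every internal $A\subseteq[n]$ is the image of an initial interval under an internal permutation, so
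$$|\alpha A|=\alpha(|A|).\tag{1}$$
Thus the isomorphism descends to an isometric isomorphism $\Phi_\alpha:S(n)\to S(\alpha(n))=S(n')$. Replacing $n$ by some $\tilde n\sim n$ does not change $\Phi_\alpha$. Consequently $\Phi_{\alpha\beta}=\Phi_\alpha\Phi_\beta$.

**Lemma 3.2.** *Let $\alpha\in\operatorname{Aut}R(n)$. Then $\alpha(n)\sim n$. If $\alpha\ne\mathrm{id}$, then $\alpha$ moves a prime $p\le n^{1/4}$, and some sofic representation $\theta:\mathrm{SL}_2(\mathbb Z)\to S(n)$ is not conjugate to $\Phi_\alpha\circ\theta$.*

*Proof.* The standard powers of $\alpha(n^n)=\alpha(n)^{\alpha(n)}$ are cofinal in $R(n)$. Hence $\alpha(n)/n$ lies between two positive constants. For $k=\lfloor\log_2n\rfloor$, the difference $\alpha(k)-k$ is therefore a standard integer. It is divisible by every standard positive integer, since $\alpha$ preserves residues. So $\alpha(k)=k$, and $\alpha(n)/2^k\approx n/2^k$. This proves $\alpha(n)\sim n$.

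Suppose $\alpha$ fixes every prime up to $n^{1/4}$. If it fixes the $i$-th prime, then it fixes $i$, by (1). By Chebyshev's estimate, it fixes all positive $i\le n^{1/5}$. These generate $\mathbb Z\langle n\rangle$, so $\alpha=\mathrm{id}$ by Lemma 3.1(b).

Now let $p\le n^{1/4}$ be a prime with $p'=\alpha(p)\ne p$. Both primes are infinite. Put $\ell=\lfloor n/p^2\rfloor$, and identify $\mathbb F_p^2\times[\ell]$ with $[p^2\ell]$ lexicographically. The linear action on the first factor defines a sofic representation $\theta$. Then $\Phi_\alpha\theta$ is the analogous action on $\mathbb F_{p'}^2\times[\alpha(\ell)]$.

A conjugacy between them would give the graph $Q$ of an internal partial injection,
$$Q\subseteq(\mathbb F_p^2\setminus0)\times[\ell]\times(\mathbb F_{p'}^2\setminus0)\times[\alpha(\ell)],$$
with $|Q|\sim n$ and $|sQ\triangle Q|/|Q|\approx0$ for both generators $s$. Since $p\ne p'$, the internal group ${}^*\mathrm{SL}_2(\mathbb Z)$ maps onto $\mathrm{SL}_2(\mathbb F_p)\times\mathrm{SL}_2(\mathbb F_{p'})$. Each of its orbits on the displayed set thus has $(p^2-1)(p'^2-1)$ points, of which at most $p^2-1$ lie in $Q$. Summing (Q3) over the orbits bounds $\sum_s|sQ\triangle Q|/|Q|$ below by a positive constant. This is a contradiction. ∎

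## 4. Recovering arithmetic

In Sections 4 and 5, fix an isomorphism $\Phi:S(n)\to S(n')$. Put
$$c=c_0+5,\qquad t=\lfloor\tfrac12\log_2n\rfloor,\qquad v=\lfloor n/t^{2c}\rfloor .$$
Since $vt^{2c}\sim n$, we may replace $n$ by $vt^{2c}$, keeping $t$ and $v$. Then
$$t/\log_2n\approx1/2,\qquad 2^t/v\approx0.\tag{2}$$
Set
$$V=[v],\quad T=[t],\quad Z_j=V\times T^j,\quad Y=Z_c,\quad X=Z_{2c},\quad m=|Y|,\quad X'=[n'].$$
Let $\pi_j:X\to Z_j$ be the projection onto the initial coordinates. A *box* is a product of finitely many intervals $[a]$. We identify boxes with intervals lexicographically. Ring isomorphisms act coordinatewise on boxes and respect these identifications.

For standard $r$, call $L\subseteq P(Y)^r$ *easy* if it is nonempty and is the set accepted by an internal circuit of size $O(m\log^4m)$. On tuples of sets, use the distance $\delta(A,B)=\sum_i\mu(A_i\triangle B_i)$.

**Lemma 4.1.** *If $L$ is easy, there is an internal $L'\subseteq P(X')^r$ whose image in $\mathcal B(X')^r$ is exactly*
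$$\Lambda=\{\Phi_*(\pi_c^{-1}a):a\in L\}.$$

*Proof.* The list given by (Q1) has length $O(m\log^{c_0+4}m)$, which is less than $n$. Repeat the whole list as often as fits in $n$ places, and pad it with trivial constraints. The constraints are now indexed by $X$, and (Q1) holds with $\kappa/2$ in place of $\kappa$.

We next use the standard degree reduction by expanders. Label the points of $\Omega=X\times\{1,\dots,r+q\}$ by variables as follows. For $i\le r$, the label of $(x,i)$ is the input bit of $a_i$ at $\pi_c(x)$. The label of $(x,r+j)$ is the $j$-th variable of constraint $x$. Applying (Q2) to each label class gives internal permutations $\tau_1,\dots,\tau_d$ of $\Omega$.

Regard an internal $D\subseteq\Omega$ as a tuple $(D_1,\dots,D_{r+q})$ of subsets of $X$. Let $\operatorname{Bad}(D)$ be the set of $x$ whose constraint rejects $(D_{r+1}(x),\dots,D_{r+q}(x))$. Put
$$e(D)=\mu(\operatorname{Bad}(D))+\frac1n\sum_l|\tau_lD\triangle D|.$$
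There is a constant $C$ such that:

(i) for each $a\in L$, some $D$ has $e(D)=0$ and $(D_1,\dots,D_r)=\pi_c^{-1}a$;

(ii) for each $D$, some $a\in L$ has $\delta((D_1,\dots,D_r),\pi_c^{-1}a)\le Ce(D)$.

For (i), use a satisfying assignment. For (ii), take the majority value of $D$ on each label class. By (Q2), this changes at most $ne(D)/\eta$ points. The resulting assignment violates at most a fraction $(1+1/\eta)e(D)$ of the constraints, so (Q1) gives (ii).

The function $e$ is a finite sum of measures of Boolean combinations of fixed sets and fixed translates of the $D_i$. For the first term, partition $X$ according to the finitely many Boolean functions of $q$ variables. For the second, let $F_{lij}$ be the set of $x$ with $\tau_l(x,i)\in X\times\{j\}$, and extend the resulting injection $F_{lij}\to X$ to $g_{lij}\in\operatorname{Sym}(X)$. Then
$$|\tau_lD\triangle D|=\sum_{i,j}\big|F_{lij}\cap(D_i\triangle g_{lij}^{-1}D_j)\big|.$$
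Replace these finitely many parameters by representatives of their images under $\Phi$ and $\Phi_*$. By Lemma 2.4, we obtain an internal function $e'$ with $e'(D')\approx e(D)$ whenever $D'$ represents $\Phi_*(D)$.

For $A\in P(X')^r$, let $\varphi(A)$ be the minimum of $e'$ over tuples beginning with $A$. By (i), $\varphi$ is infinitesimal on all representatives of elements of $\Lambda$. By (ii), for each $A$ there is such a representative $B$ with $\delta(A,B)\lesssim C\varphi(A)$. The internal statement
$$\forall A\ \exists B:\quad\varphi(B)\le\varepsilon\ \text{ and }\ \delta(A,B)\le C\varphi(A)+\varepsilon$$
therefore holds for all standard $\varepsilon>0$. By overspill, it holds for some infinitesimal $\varepsilon>0$.

Put $L'=\{B:\varphi(B)\le\varepsilon\}$ for this $\varepsilon$. Its image is contained in $\Lambda$ by (ii). The displayed statement shows that its image contains $\Lambda$. ∎

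Call a ring isomorphism $\alpha:\mathbb Z\langle n\rangle\to\mathbb Z\langle\alpha(n)\rangle$ *exact at $M$* if $A\mapsto\alpha A$ is a bijection $P([M])\to P([\alpha(M)])$. Exactness at $M$ has three consequences.

- **(E1)** The same holds for each box of size $O(M)$. To see this, cut the box into finitely many intervals.
- **(E2)** If $Z$ is a box with $|Z|\log n=O(M)$, then $u\mapsto u^\alpha$ is a bijection between the internal self-maps of $Z$ and those of $\alpha Z$. Write the values in binary and use (E1).
- **(E3)** For $A\in P([M])$, the numbers $|A|$ and $|\alpha A|$ have the same parity. Indeed, $W=\{i\le M:|A\cap[i]|\text{ is odd}\}$ is the unique internal solution of $W(0)=0$, $W(i+1)=W(i)+A(i)$ over $\mathbb F_2$. The set $\alpha W$ is internal and solves the corresponding recursion.

**Proposition 4.2.** *There are a ring isomorphism $\alpha:\mathbb Z\langle n\rangle\to\mathbb Z\langle\alpha(n)\rangle$, exact at $m$, and an internal map $p:X'\to\alpha Y$, such that*
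$$\Phi_*(\pi_c^{-1}a)\approx p^{-1}(\alpha a)\qquad(a\in P(Y)).$$

*Proof.* Take $G$ from Lemma 2.3 with $M=m$, and put $E(a)=(a,Ga)$. Distinct values of $E$ have distance at least $1/10$.

Apply Lemma 4.1 to the easy set $E(P(Y))$. Distances in the resulting set $L'$ are either infinitesimal or $\gtrsim1/10$. Thus "$\delta<1/20$" is an internal equivalence relation on $L'$. Choose an internal transversal $Q$. There is a bijection $F:P(Y)\to Q$ determined by
$$F(a)\approx\Phi_*(\pi_c^{-1}E(a)).$$

If $L\subseteq P(Y)^r$ is easy, then so is its coordinatewise encoding $E(L)$. A tuple in $Q^r$ belongs to $F(L)$ exactly when it is within $1/20$ of the internal set that Lemma 4.1 assigns to $E(L)$. Hence **$F$ takes easy relations to internal relations.**

Inclusion is easy. So $Q$ is an internal hyperfinite Boolean algebra, and it is therefore the algebra of all internal subsets of its atoms.

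Identify $Y$ with $[m]$. The relations $i<j$, $i+j=k$ and $ij=k$ on singletons are easy, since a singleton can be recognized and converted to binary with $O(m\log m)$ gates. The image of the order identifies the atoms of $Q$ internally with an interval $[m']$. The images of $+$ and $\times$ are internal and satisfy the usual recursions. By internal induction, they are the true addition and multiplication relations on $[m']$.

Define $\alpha$ by $F(\{i\})=\{\alpha(i)\}$. By Lemma 3.1(a), it extends to $\mathbb Z\langle m\rangle=\mathbb Z\langle n\rangle$. Under the identification $Q=P([m'])$, we have $F(a)=\alpha a$. So $\alpha$ is exact at $m$.

Finally, the first coordinate of $Q\subseteq P(X')^2$ gives an internal map $h:P([m'])\to P(X')$ with $h(\alpha a)\approx\Phi_*(\pi_c^{-1}a)$. Lemma 2.2 supplies $p$. ∎

## 5. Proofs of Theorem A and Corollary B

### Identifying the underlying sets

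Write $K=T^c$, so that $X=V\times K\times K=Y\times K$. Let $w\in\operatorname{Sym}(X)$ exchange the two copies of $K$, and put $\tilde\pi=\pi_cw$. Primes on projections denote the corresponding projections of $\alpha X$.

**Lemma 5.1.** *We have $\alpha(n)\sim n'$. After composing $\Phi$ with an inner automorphism, we may assume that $X'=\alpha X$ and*
$$\Phi_*(\pi^{-1}a)\approx\pi'^{-1}(\alpha a)\qquad(\pi\in\{\pi_c,\tilde\pi\},\ a\in P(Y)).\tag{3}$$

*Proof.* Let $w'$ represent $\Phi(w)$, and put $\tilde p=pw'$. By equivariance, $\Phi_*(\tilde\pi^{-1}a)\approx\tilde p^{-1}(\alpha a)$. The $V$-components of $\pi_c$ and $\tilde\pi$ agree. By Lemma 2.1, the $\alpha V$-components of $p$ and $\tilde p$ agree almost everywhere. Let $p_2$ be the $\alpha K$-component of $\tilde p$, and put
$$f=(p,p_2):X'\to\alpha Y\times\alpha K=\alpha X.$$
Then $\pi_c'f=p$ and $\tilde\pi'f\approx\tilde p$. It suffices to show that $f$ is a bijection after discarding negligible subsets of both sides.

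Choose an internal permutation $\tau$ that cyclically permutes each fibre of $f$. Then $\Phi^{-1}(\tau)$ fixes every class in $\mathcal B(Y\times K)$ that depends on only one of the two coordinates. By Lemma 2.1, it is trivial. So $\tau\approx\mathrm{id}$, and $f$ is injective off a negligible set.

Regard $X$ as the group $\mathbb Z/m\times\mathbb Z/|K|$. Let $\tau_s$ represent the image under $\Phi$ of translation by $s$. Equivariance and Lemma 2.1, applied to each coordinate, give $f\tau_s\approx f+\alpha(s)$. Thus every translation of $\alpha X$ changes the measure $f_*\mu$ infinitesimally in total variation. Averaging over the translations shows that $f_*\mu$ is infinitesimally close to uniform. So the image of $f$ has negligible complement. ∎

The situation is now symmetric. Exactness at $m$, (2) and (3) also hold for $\Phi^{-1}$ and $\alpha^{-1}$, with parameters $\alpha(n),\alpha(t),\alpha(v)$.

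### Gaining logarithmic factors

For $c\le j\le2c$, consider the following statement.

**$(H_j)$** The map $\alpha$ is exact at $|Z_j|$, and $\Phi_*(\pi_j^{-1}a)\approx\pi_j'^{-1}(\alpha a)$ for all $a\in P(Z_j)$.

This statement is also symmetric, and $(H_c)$ holds.

**Proposition 5.2.** *Assume $(H_j)$. Then:*

1. *$\alpha$ is exact at $|Z_j|\,t$;*
2. *for $\sigma\in\operatorname{Sym}(Z_j)$, the map $\sigma^\alpha$ is internal and $\Phi(\sigma\times\mathrm{id})\approx\sigma^\alpha\times\mathrm{id}$;*
3. *if $j<2c$, then $(H_{j+1})$ holds.*

*Proof.* Write $Z=Z_j$ and $\pi=\pi_j$. Since $\Phi_*$ preserves measure, $(H_j)$ gives
$$\mu(\alpha a)\approx\mu(a)\qquad(a\in P(Z)).\tag{4}$$

*Sorting.* For each internal $A\subseteq Z\times T$, there are $\sigma\in\operatorname{Sym}(Z)$, an internal $B\subseteq V\times T$ and a negligible $N\subseteq Z$ such that
$$(z,s)\in A\iff(\operatorname{pr}_V\sigma z,\,s)\in B\qquad(z\notin N,\ s\in T).\tag{5}$$
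Indeed, sort the points $z$ by their rows $\{s:(z,s)\in A\}$, of which there are at most $2^t$ kinds. Cut the sorted list into $v$ equal blocks. At most $2^t$ blocks contain more than one kind, and their union $N$ is negligible by (2). Let $\sigma$ send the blocks to the fibres of $\operatorname{pr}_V$, and let $B$ record a row from each block.

*Proof of 1.* Let $A\subseteq Z\times T$ be internal, and choose $\sigma,B$ as in (5). Denote the columns by $A_s\subseteq Z$ and $B_s\subseteq V$. The set $\alpha B$ is internal, since $vt\le m$. Let $\tau$ represent $\Phi(\sigma\times\mathrm{id})$, and define the internal family
$$U_{s'}=\tau^{-1}\pi_0'^{-1}\big((\alpha B)_{s'}\big)\qquad(s'\in\alpha T).$$
By (5), $\pi^{-1}A_s\approx(\sigma\times\mathrm{id})^{-1}\pi_0^{-1}B_s$ for every $s$. Applying $\Phi_*$ and $(H_j)$ gives
$$U_{\alpha(s)}\approx\pi'^{-1}\alpha(A_s)\qquad\text{for every }s\in T.$$
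We thus have an internal family of approximations to the columns of $\alpha A$. It remains to correct their errors.

Take $\gamma$ and $G$ from Lemma 2.3 with $M=|Z|$. By (E1), $\alpha\gamma$ is internal. Let $G'$ be the linear map it defines. By (E3), $\alpha(Ga)=G'(\alpha a)$ for all $a\in P(Z)$. By (4) and exactness,
$$\mu(a')+\mu(G'a')>1/11\qquad(\varnothing\ne a'\in P(\alpha Z)).$$
Apply the preceding construction to the internal set with columns $GA_s$. This gives an internal family $(W_{s'})$ with $W_{\alpha(s)}\approx\pi'^{-1}G'\alpha(A_s)$ for every $s$.

For each $s'\in\alpha T$, the column $(\alpha A)_{s'}$ is therefore the unique $a'\in P(\alpha Z)$ satisfying
$$\mu(\pi'^{-1}a'\triangle U_{s'})+\mu(\pi'^{-1}G'a'\triangle W_{s'})<1/30.$$
This is an internal definition of $\alpha A$. By symmetry, $\alpha^{-1}$ also takes internal subsets of $\alpha(Z\times T)$ to internal sets.

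*Proof of 2.* By part 1, (2) and (E2), the map $\sigma^\alpha$ is internal. Let $\tau$ represent $\Phi(\sigma\times\mathrm{id})$. Equivariance and $(H_j)$ give $(\pi'\tau)^{-1}a'\approx(\sigma^\alpha\pi')^{-1}a'$ for all $a'\in P(\alpha Z)$. So $\pi'\tau\approx\sigma^\alpha\pi'$ by Lemma 2.1.

The projection onto the remaining $2c-j$ coordinates factors through $\tilde\pi$, and $\sigma\times\mathrm{id}$ preserves it. By (3) and Lemma 2.1, $\tau$ preserves these coordinates almost everywhere. Hence $\tau\approx\sigma^\alpha\times\mathrm{id}$.

*Proof of 3.* Exactness is part 1. Let $A\subseteq Z_{j+1}=Z\times T$ be internal, and choose $\sigma,B,N$ as in (5). Let $\tilde B\subseteq X$ be the preimage of $B$ under the $V$-coordinate and the $(j+1)$-st $T$-coordinate. These factor through $\tilde\pi$, so $\Phi_*(\tilde B)\approx\alpha\tilde B$ by (3).

The sets $\pi_{j+1}^{-1}A$ and $(\sigma\times\mathrm{id})^{-1}\tilde B$ agree outside $\pi^{-1}N$. Their images under $\alpha$ agree outside $\pi'^{-1}(\alpha N)$, which is negligible by (4). Using part 2, we obtain
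$$\Phi_*(\pi_{j+1}^{-1}A)\approx(\sigma^\alpha\times\mathrm{id})^{-1}\alpha\tilde B\approx\pi_{j+1}'^{-1}(\alpha A).\qquad∎$$

### Proof of Theorem A

After $c$ applications of Proposition 5.2, we have $(H_{2c})$. Apply the proposition once more, with $Z_{2c}=X$. Part 1 shows that $\alpha$ is exact at $nt$. By (E2) and Lemma 3.1(b), it extends to an isomorphism $R(n)\to R(\alpha(n))=R(n')$. Part 2 says that $\Phi=\Phi_\alpha$. Undoing the inner automorphism of Lemma 5.1 proves existence.

Suppose $\operatorname{Ad}(g)\Phi_\alpha=\operatorname{Ad}(h)\Phi_\beta$. Then $\Phi_{\beta^{-1}\alpha}$ is inner, so $\alpha=\beta$ by Lemma 3.2. A central element fixes the support of every involution, so it is trivial by Lemma 2.1. Hence $g=h$.

The remaining assertions follow from Lemma 3.2 and the identity $\Phi_{\alpha\beta}=\Phi_\alpha\Phi_\beta$. ∎

### Proof of Corollary B

1. Take $n''=\alpha(n)$ and represent $g$ in $\operatorname{Sym}(n'')$. The lift is $\sigma\mapsto g\sigma^\alpha g^{-1}$.
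2. This follows from Theorem A and Lemma 3.2, since $\mathrm{SL}_2(\mathbb Z)$ has two generators.
3. The group $\operatorname{Aut}R(n)$ acts faithfully by order automorphisms on a linearly ordered set. Such a group is left-orderable, and hence torsion-free.
4. By Lemma 3.2, a nontrivial $\alpha$ moves a prime $p\le n^{1/4}$, and then $\alpha(p)\le n$. It induces an isomorphism from $R(n)/(p)={}^*\mathbb Z/(p)$ to ${}^*\mathbb Z/(\alpha(p))$, contrary to the hypothesis. ∎

## 6. Proof of Theorem C

Let $\Gamma\ne1$ be left-ordered, with $|\Gamma|\le\mathfrak c$. By Theorem A, it suffices to make $\Gamma$ act faithfully on $R(n)$.

**The CH assertion.** The theory of $({}^*\mathbb N,+,\times,n)$ has definable Skolem functions. By the Ehrenfeucht–Mostowski theorem, it has a model generated by distinct indiscernibles $b_\gamma<n$, indexed by the ordered set $\Gamma$. Left translation gives an action of $\Gamma$ on this model that fixes $n$ and is faithful on $[n]$. The action extends to an ultrapower by a nonprincipal ultrafilter on $\mathbb N$. Under CH, this ultrapower and $({}^*\mathbb N,+,\times,n)$ are both saturated of cardinality $\aleph_1$. They are therefore isomorphic, and the action restricts faithfully to $R(n)$.

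**The ZFC assertion.** We construct a Boolean ultrapower with a $\Gamma$-action, and realize it as an initial segment of an ordinary ultrapower. For the technique of passing between the two kinds of ultrapower, compare [JS].

Let $\mathcal N$ be $\mathbb N$ with all finitary relations. As above, there is $N_0\succ\mathcal N$ of size at most $\mathfrak c$, with an infinite element $n$ and a $\Gamma$-action that fixes $n$ and is faithful on $[n]$.

For a complete Boolean algebra $\mathbb B$, let $\mathbb N^{\mathbb B}$ be the set of sequences $(a_k)_{k\in\mathbb N}$ of disjoint elements with join $1$. For $\varrho\subseteq\mathbb N^r$, put
$$\|\varrho(a^1,\dots,a^r)\|=\bigvee_{\bar k\in\varrho}\ \bigwedge_i a^i_{k_i}.$$
An ultrafilter $\mathcal V$ on $\mathbb B$ gives an elementary extension $\mathbb N^{\mathbb B}/\mathcal V$ of $\mathcal N$, and complete subalgebras give elementary submodels [M].

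For $\xi\le\omega_1$, let $\mathbb B_\xi$ be the regular open algebra of the product space $\mathbb N^{\xi\times\mathfrak c}$. These Cohen algebras form a chain of complete subalgebras. By the countable chain condition, each has size at most $\mathfrak c$, and every countable subset of $\mathbb B=\mathbb B_{\omega_1}$ lies in an earlier one. We choose increasing ultrafilters $\mathcal V_\xi$ and put $M_\xi=\mathbb N^{\mathbb B_\xi}/\mathcal V_\xi$. Thus $M_0=\mathcal N$.

*Claim.* If $M_\xi\prec N$ and $|N|\le\mathfrak c$, then $\mathcal V_{\xi+1}$ can be chosen so that $N$ embeds elementarily in $M_{\xi+1}$ over $M_\xi$.

Assign to each $b\in N$ a different new coordinate $x_b$, regarded as an element of $\mathbb N^{\mathbb B_{\xi+1}}$. Consider all values $\|\varrho(\bar a,x_{b_1},\dots,x_{b_r})\|$, where $\bar a$ comes from $\mathbb N^{\mathbb B_\xi}$, the $b_i$ are distinct, and $N\models\varrho(\bar a,\bar b)$. This family is closed under finite meets.

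Each member meets every $u\in\mathcal V_\xi$. Indeed, $M_\xi\models\exists\bar y\,\varrho(\bar a,\bar y)$, so some $(\bar k,\bar l)\in\varrho$ has $u\wedge\|\bar a=\bar k\|\ne0$. The new coordinates can independently take the values $\bar l$. Let $\mathcal V_{\xi+1}$ contain the family and $\mathcal V_\xi$. Since every definable relation is named in the language, $b\mapsto x_b$ is the required embedding. This proves the claim.

We now construct
$$M_0\prec N_0\prec M_1\prec N_1\prec\cdots$$
through all countable ordinals, with compatible $\Gamma$-actions on the $N_\xi$. The claim gives $M_{\xi+1}$ from $N_\xi$. At limits, let $\mathcal V_\xi$ extend the earlier ultrafilters.

Given $M_\xi$ with $0<\xi<\omega_1$, the model $\bar N=\bigcup_{\zeta<\xi}N_\zeta\prec M_\xi$ has a $\Gamma$-action. The elementary diagram of $M_\xi$ is finitely satisfiable in $\bar N$, with the constants from $\bar N$ fixed. By compactness, $(\bar N,(\gamma)_{\gamma\in\Gamma})$ has an elementary extension of size at most $\mathfrak c$ in which $M_\xi$ embeds elementarily over $\bar N$. Take this as $N_\xi$.

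The final model $M=M_{\omega_1}=\bigcup_{\xi<\omega_1}N_\xi$ has a $\Gamma$-action that fixes $n$ and is faithful on $[n]$.

The power set of $\mathbb N$ contains a free Boolean algebra on $\mathfrak c$ generators. By Sikorski's extension theorem, there is therefore a surjective homomorphism $\psi:\mathcal P(\mathbb N)\to\mathbb B$. Put $\mathcal U=\psi^{-1}(\mathcal V_{\omega_1})$.

Call $f:\mathbb N\to\mathbb N$ *good* if the sequence $\hat f=(\psi(f^{-1}\{k\}))_k$ has join $1$. Every element of $\mathbb N^{\mathbb B}$ is some $\hat f$: lift its terms, make the lifts disjoint, and add any uncovered points to the first lift. For good $f_1,\dots,f_r$, we have
$$\psi\{i:\varrho(f_1(i),\dots,f_r(i))\}=\|\varrho(\hat f_1,\dots,\hat f_r)\|,$$
because $\ge$ holds both for $\varrho$ and for its complement. Hence the classes of good functions form a copy of $M$ in $\mathbb N^{\mathbb N}/\mathcal U$. In particular, $\mathcal U$ is nonprincipal.

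If $f\le g$ pointwise and $g$ is good, then $f$ is good, since each fibre of $g$ is covered by finitely many fibres of $f$. Thus $M$ is an initial segment of the ultrapower. It contains $n^{Cn}$ for every standard $C$, so it contains the nonnegative part of $R(n)$. The action of $\Gamma$ fixes $n$, and hence induces a faithful action on $R(n)$. ∎
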